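\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title[Non-homogeneous invariant measures]
{Non-homogeneous measures\\ for the diagonal action on quotients of\\
$\PGL_2(\bR)\times\PGL_2(\bQ_p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

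\begin{abstract}
By means of a substitution on the solutions of a discrete integrable
equation, we construct for every prime $p$ a compact irreducible
arithmetic quotient of $\PGL_2(\bR)\times\PGL_2(\bQ_p)$ on which the
full diagonal group has minimal sets and ergodic probability measures
that are not homogeneous. The entropy hypothesis in Lindenstrauss's
measure rigidity theorem thus cannot be removed.
\end{abstract}

\maketitle

\section{Introduction}

The rigidity of diagonal actions of higher rank first appeared in the
work of Cassels and Swinnerton-Dyer \cite{CS} on products of linear
forms, and in Furstenberg's theorem \cite{Fu} on multiplication by $2$
and $3$. Katok and Spatzier \cite{KS} and Margulis \cite{Ma} later
conjectured that the ergodic measures of such actions are homogeneous
unless the action has a factor of rank one. Margulis made the parallel
conjecture for orbit closures. A form that allows $p$-adic groups is
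\cite[Conjecture 2.4]{EL06}. For the product of a real and a $p$-adic
$\mathrm{SL}_2$, Lindenstrauss \cite{Li} classified the measures of
positive entropy. This is the basis of his work on arithmetic quantum
unique ergodicity, and of the work of Einsiedler and Kleinbock \cite{EK}
on the $p$-adic Littlewood conjecture. The classification was extended to
many other groups \cite{EKL,EL15}, still under an entropy hypothesis.
Here we show that, without this hypothesis, both conjectures fail on
compact irreducible quotients of $\PGL_2(\bR)\times\PGL_2(\bQ_p)$, for
every prime $p$.

Section \ref{sec:main} contains the precise statements, together with a
variant for non-compact quotients. In Section \ref{sec:link}, we attach
quaternions to certain patterns of angles on the square grid. In
Section \ref{sec:frames}, we turn sets of patterns into compact
invariant sets. Aperiodic patterns are built in Section \ref{sec:fam},
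and the theorems are deduced in Section \ref{sec:proof}.

\section{Notation and main results}
\label{sec:main}

Let $k$ be either $\bQ$ or $\bQ(\sqrt{-3})$. We denote by $\infty$ its
archimedean place, we fix a finite place $\gp$, and we write $\cO_S$ for
the ring of $S$-integers of $k$, where $S=\{\infty,\gp\}$. For
$a,b\in k^\times$, the symbol $(a,b)_k$ stands for the quaternion algebra
over $k$ generated by two anticommuting elements with squares $a$ and $b$.

Let $D$ be a quaternion algebra over $k$ that splits at both places of
$S$. A subgroup $\Gamma$ of $D^\times/k^\times$ is \emph{$S$-arithmetic}
if it is commensurable with the stabilizer, under conjugation, of an
$\cO_S$-lattice of $D$. Once isomorphisms
$D\otimes k_v\simeq\Mat_2(k_v)$ are chosen for $v\in S$, such a group
becomes an irreducible lattice of
\[
 G=\PGL_2(k_\infty)\times\PGL_2(k_\gp).
\]
The quotient $X=\Gamma\backslash G$ is compact exactly when $D$ is a
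division algebra \cite[Chapter 5]{PR}. The full diagonal subgroup
$A=A_\infty\times A_\gp$ of $G$ acts on $X$ from the right.

\begin{definition}
A closed subset of $X$ is \emph{homogeneous} if it is an orbit $xH$ of a
closed subgroup $H$ of $G$ containing $A$. A probability measure on $X$ is
\emph{homogeneous} if it is the $H$-invariant measure on such an orbit.
\end{definition}

Suppose that $k=\bQ$ and that $D$ is a division algebra. The non-trivial
proper connected $\bQ$-subgroups of $D^\times/\bQ^\times$ are then tori,
so the exception for factors of rank one does not arise. The conjectures
thus predict that every $A$-orbit closure and every $A$-invariant ergodic
probability measure on $X$ is homogeneous. For the measures with positive
entropy under $A_\infty$, this is known by \cite{Li,EL15}. Our main result
refutes both predictions.

\begin{theorem}
\label{thm:main}
Let $p$ be a prime number and let $r\ge1$ be an integer. Then
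$D=(-3,\,p^{2r}+1)_\bQ$ is a division algebra that splits at $\infty$ and
at $p$. For each $S$-arithmetic subgroup $\Gamma$ of
$D^\times/\bQ^\times$, the space
\[
 X=\Gamma\backslash\big(\PGL_2(\bR)\times\PGL_2(\bQ_p)\big)
\]
has a non-empty compact $A$-invariant subset $Y$ which contains no
homogeneous closed set. In particular, $X$ carries an $A$-invariant
ergodic probability measure which is not homogeneous.
\end{theorem}

The same construction applies to the split algebra over the Eisenstein
field, where it disproves the $\gp$-adic analogue of the conjecture of
Cassels, Swinnerton-Dyer and Margulis on bounded orbits.

\begin{theorem}
\label{thm:split}
Let $k=\bQ(\sqrt{-3})$, let $\gp$ be any finite place of $k$, and let
\[
 X=\PGL_2(\cO_S)\backslash\big(\PGL_2(\bC)\times\PGL_2(k_\gp)\big).
\]
Then $X$ has a non-empty compact $A$-invariant subset $Y$ which contains
no homogeneous closed set. In particular, some $A$-orbits in $X$ are
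bounded but not closed.
\end{theorem}

The last assertion is of interest mainly when $\gp$ lies above a split
prime. For the other primes, bounded orbits also come from compact
quotients defined over $\bQ$.

Several kinds of irregular orbits are known for other groups. The
examples of Rees (see \cite[\S1.2]{EKL}) have a factor of rank one. Those
of Maucourant \cite{Mau}, Shapira \cite{Sha} and Tomanov \cite{To} involve
either unbounded orbits or tori that are not maximal. Wang and Wei
\cite{WW} recently used bounded geodesics on the modular surface to
produce bounded orbits with non-homogeneous closure for the full
diagonal group of $\mathrm{Sp}_{2m}(\bR)$. None of these constructions
applies to the spaces of Theorem \ref{thm:main}.

The closest precedent is in positive characteristic. Adiceam, Nesharim
and Lunnon \cite{ANL} disproved the $t$-adic Littlewood conjecture in
characteristic $3$ with a substitution tiling of the plane. Lai and
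Sprang \cite{LS} treated all odd characteristics, and Huang and Shi
\cite{HS} obtained bounded non-closed diagonal orbits over function
fields. We take from \cite{ANL} the idea of a planar substitution. The
coding of diagonal orbits by tilings goes back to Mozes \cite{Mo}, and
the specialization of self-similar polynomial identities at a large
integer is familiar from folded continued fractions \cite{Shl}.

Our method does not reach the lattice $\PGL_2(\bZ[1/p])$, because the
algebras that it produces over $\bQ$ are ramified at $2$ or at $3$. It
therefore leaves the $p$-adic Littlewood conjecture open.

\section{Link with patterns of angles}
\label{sec:link}

We work with the square grid whose \emph{vertices} are the points of
$2\bZ^2$. Its \emph{edges} are oriented to the right or upwards, and we
identify them with their midpoints. These are the points $(m,n)\in\bZ^2$
with $m+n$ odd, the edge being horizontal for even $n$ and vertical for
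odd $n$. A \emph{cell} is a unit square with corners in $\bZ^2$. Each face
of the grid thus consists of four cells. The corners of a cell are a
vertex, a horizontal edge, a vertical edge and the center of a face.

For odd $x\in\bZ/12\bZ$, put $\tau(x)=\tan(\pi x/12)$. The six numbers so
obtained are $\pm1$ and $\pm2\pm\sqrt3$. They are distinct units of norm
$1$ in $\bZ[\sqrt3]$. We denote by $\cU$ the set of ratios
$\tau(x)/\tau(y)$ with $x\ne y$. It is stable under inversion and does
not contain $1$.

\begin{definition}
\label{def:pattern}
Let $\phi$ assign to each edge a label in $\bZ/12\bZ$, even for the
horizontal edges and odd for the vertical ones. The \emph{angle} of a cell
is $\beta-\alpha$, where $\alpha$ and $\beta$ are the labels of its
horizontal and vertical edges. We call $\phi$ a \emph{pattern} if the
following conditions hold.
\begin{itemize}
\item[(P1)] The angles of the four cells around the midpoint of any edge
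satisfy
$\tau(\theta_{NE})\tau(\theta_{SW})=\tau(\theta_{NW})\tau(\theta_{SE})$.
\item[(P2)] Any two cells with a common side have angles that are distinct
modulo $4$.
\end{itemize}
\end{definition}

The set $\Omega_0$ of all patterns is compact for the product topology.
Each $z\in2\bZ^2$ acts on it by the translation $\phi^z(w)=\phi(w+z)$. The
\emph{rows} of $\phi$ are the sequences $(\phi(2i+1,n))_{i\in\bZ}$ with
$n$ even.

For an edge $w$, choose two cells on the same side of $w$, with angle
$\theta_1$ along its initial half and $\theta_2$ along its terminal half,
and set
\[
 \rho(w)=\tau(\theta_2)/\tau(\theta_1).
\]
By (P1), this ratio is the same for both sides. By (P2), it belongs to
$\cU$. Condition (P2) also shows that consecutive edges on a line of the
grid have distinct labels.

Now let $K=k(\sqrt3)$, fix $t\in k^\times$, and define
\[
 R=\mat{1}{-\tau(1)}{\tau(1)}{1},
 \qquad
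 N(\rho,s)=\mat{1}{(\rho-1)s}{0}{\rho}.
\]
The matrix $R$ is proportional to the rotation of angle $\pi/12$, and has
determinant $4\tau(1)$. The matrix $N(\rho,s)$ has the eigenvectors
$(1,0)$ and $(s,1)$, with eigenvalues $1$ and $\rho$. It is therefore
multiplicative in $\rho$. For $x\in\bZ/12\bZ$ and $\rho\in\cU$, put
\begin{equation}
\label{eq:M}
 M(x,\rho)=R^xN(\rho,s)R^{-x}
 \quad\text{where}\quad
 s=\begin{cases} t&\text{if $x$ is even,}\\
   -1/t&\text{if $x$ is odd.}\end{cases}
\end{equation}
Given a pattern $\phi$, we attach to each edge $w$ the matrix
$M_w=M(\phi(w),\rho(w))$, and to the reversed edge its inverse. The
\emph{transport} along a path of the grid is the product of these
matrices, with later edges written on the left.

The next result is a real form of the Lax representation of the
cross-ratio equation, due to Nijhoff and Capel \cite{NC}, and (P1) is the
relation between the radii in Schramm's circle patterns \cite{Sc}. The
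connection between the two is explained in \cite{BS}. We give a direct
proof.

\begin{proposition}
\label{prop:flat}
For any pattern, the transport along a path depends only on the endpoints
of the path.
\end{proposition}

\begin{proof}
Consider a cell $Q$ with labels $\alpha,\beta$ as in Definition
\ref{def:pattern}, and let $\kappa=1/\tau(\beta-\alpha)$. Setting
\[
 E=\mat{1}{-t-1}{0}{t},\qquad E'=\mat{0}{-1}{t}{t+1},
\]
we have
\[
 E\,N(\kappa,t)=\mat{1}{-t-\kappa}{0}{\kappa t},
 \qquad
 E'N(\kappa,-1/t)=\mat{0}{-\kappa}{t}{1+\kappa t}.
\]
Multiplying out, we find
\[
 \mat{1}{-t-\kappa}{0}{\kappa t}\mat{\kappa}{-1}{1}{\kappa}
 =\mat{\kappa}{-1}{1}{\kappa}\mat{0}{-\kappa}{t}{1+\kappa t}.
\]
The factor common to both sides is proportional to $R^{\beta-\alpha}$. So
we may define an invertible matrix
\[
 T_Q=R^\alpha E\,N(\kappa,t)R^{-\alpha}
    =R^\beta E'N(\kappa,-1/t)R^{-\beta}.
\]
If $Q_1$ and $Q_2$ lie on the same side of an edge $w$, along its initial
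and terminal halves, then $M_w=T_{Q_2}^{-1}T_{Q_1}$. This follows from the
first formula for $T_Q$ when $w$ is horizontal, and from the second when
$w$ is vertical. Using the four cells of a face, we conclude that the
transport around that face is the identity.
\end{proof}

We write $M_\phi(z)$ for the transport from $0$ to a vertex $z$, and
$\Delta_t$ for the subgroup of $\PGL_2(K)$ generated by the finitely many
matrices \eqref{eq:M}. To identify this group, put
\[
 J=\mat{0}{-1}{1}{0},\qquad P=\mat{t}{1}{1}{-t},
\]
and let $D_t\subset\Mat_2(K)$ be the $k$-algebra generated by $\sqrt3J$
and $P$. Since $PJ=-JP$ and $P^2=t^2+1\neq0$, we have
$D_t\simeq(-3,t^2+1)_k$.

\begin{lemma}
\label{lem:descent}
The subgroup $D_t^\times/k^\times$ of $\PGL_2(K)$ contains $\Delta_t$ and
the class of $R^2$.
\end{lemma}

\begin{proof}
Let a bar denote the conjugation of $K$ over $k$, and let $\sim$ denote
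proportionality. Expanding in the basis $1,P,J,JP$ shows that
\[
 D_t=\{M\in\Mat_2(K)\,;\ \overline M=PMP^{-1}\}.
\]
By Hilbert's Theorem 90, an invertible matrix $M$ is thus proportional to
an element of $D_t$ as soon as $\overline M\sim PMP^{-1}$.

We have $PRP^{-1}\sim R^{-1}$. As $\overline{\tau(1)}=\tau(5)$ and
$R^6\sim J$, we also have $\overline R\sim R^5\sim R^{-1}J$. This settles
the case of $R^2$. Now let $M=M(x,\rho)$, with $s$ as in \eqref{eq:M}. The
matrix $J^xP$ has a scalar square and maps $(1,0)$ to a multiple of
$(s,1)$. So it exchanges the two eigenlines of $N(\rho,s)$. Since
$\bar\rho=1/\rho$, we obtain
\[
 \overline M\sim R^{-x}J^xN(1/\rho,s)J^{-x}R^x
 \sim R^{-x}PN(\rho,s)P^{-1}R^x\sim PMP^{-1}.\qedhere
\]
\end{proof}

\section{Frames and invariant sets}
\label{sec:frames}

For each $v\in S$, fix a completion $K_v$ of $K$ above $v$, with the
absolute value $|\ |_v$ that extends the standard one of $\bQ$. We equip
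$K_v^2$ with the Euclidean norm if $v=\infty$ and with the maximum norm
otherwise. On $\bP^1(K_v)$, we use the distance
$|\det(u,u')|_v/(\|u\|\,\|u'\|)$. In this section, all implied constants
depend only on $k$ and $\gp$.

\begin{lemma}
\label{lem:lines}
Let $v\in S$ and let $s\in K_v$ with $|s|_v$ large enough. For each
$i\in\bZ$, let $M_i=R^{x_i}N(\rho_i,s)R^{-x_i}$, where $\rho_i\in\cU$,
$x_i\in\bZ/12\bZ$ and $x_i\neq x_{i+1}$. Then there are lines
$\ell_i^+\neq\ell_i^-$ in $K_v^2$ with $M_i\ell_i^\pm=\ell_{i+1}^\pm$ and
the following properties.
\begin{itemize}
\item[1)] We have $\|M_iu\|\asymp|s|_v^{\mp1}\|u\|$ for each
$u\in\ell_i^\pm$.
\item[2)] The lines $\ell_0^\pm$ depend continuously on the sequence
$(x_i,\rho_i)_{i\in\bZ}$. They lie in a subset of $\bP^1(K_v)$ of Hausdorff
dimension less than $1$ which is independent of this sequence.
\item[3)] The line $\ell_i^+$ determines $x_i$ and $\rho_i$.
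\item[4)] Every non-empty closed subset of $\bP^1(K_v)$ that is stable under
$R^2$ and all $M_i^{\pm1}$ contains the lines $\ell_i^\pm$.
\end{itemize}
\end{lemma}

\begin{proof}
Identify the line through $(\xi,1)$ with $\xi\in K_v$, and the line
through $(1,0)$ with $\infty$. We have $R^j\infty\neq\infty$ for
$j\not\equiv0\bmod12$. So we may fix $b>0$ so large that, for
\[
 B=\{\xi\,;\ |\xi|_v\ge b\}\cup\{\infty\},
\]
the twelve compact sets $B_j=R^jB$ are pairwise disjoint. The matrix
$N(\rho,s)^{-1}$ acts by $\xi\mapsto\rho\xi+(1-\rho)s$. It maps the
complement of $B$ into the disk
\begin{equation}
\label{eq:disk}
 |\xi-(1-\rho)s|_v\le b\,|\rho|_v .
\end{equation}
For large $|s|_v$, the disks attached to the various $\rho\in\cU$ are
pairwise disjoint and contained in $B$. Moreover, on the complement of
$B$, this map multiplies projective distances by $O(|s|_v^{-2})$, and the
matrix multiplies norms of vectors by a factor $\asymp|s|_v$. As $\cU$ is
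stable under inversion, both $M_i$ and $M_i^{-1}$ therefore send the
complement of $B_{x_i}$ into $B_{x_i}$, with the same estimates.

Since consecutive labels are distinct, each of the intersections
\[
 \bigcap_{n>i}M_i^{-1}\cdots M_{n-1}^{-1}B_{x_n}
 \qquad\text{and}\qquad
 \bigcap_{n<i}M_{i-1}\cdots M_nB_{x_{n-1}}
\]
is nested and reduces to one point. We call these points $\ell_i^+$ and
$\ell_i^-$. They lie in $B_{x_i}$ and $B_{x_{i-1}}$ respectively, so they
are distinct, and they satisfy $M_i\ell_i^\pm=\ell_{i+1}^\pm$.

Property 1) holds because $\ell_i^-$ and $\ell_{i+1}^+$ lie outside
$B_{x_i}$. The uniform contraction gives the continuity in 2). It also
shows that, for each $n\ge1$, the possible lines $\ell_0^\pm$ are covered
by $O\big((12\,|\cU|)^n\big)$ sets of diameter at most $(c|s|_v^{-2})^n$,
with $c$ independent of $s$. This yields the bound on the dimension.
Property 3) holds because $\ell_i^+\in B_{x_i}$ and $R^{-x_i}\ell_i^+$
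lies in the disk \eqref{eq:disk} for $\rho=\rho_i$.

Finally, let $Z$ be a set as in 4) and let $\ell\in Z$. For each $n$, one
of $\ell$ and $R^2\ell$ lies outside $B_{x_n}$, and $M_n$ maps it into
$B_{x_n}$. Thus $Z$ meets every term of the above nested intersections,
and so it contains $\ell_i^\pm$.
\end{proof}

For the rest of this section, we assume that $t$ has the following
properties.
\begin{itemize}
\item[(T1)] The algebra $D=D_t$ splits at $\infty$ and at $\gp$.
\item[(T2)] The group $\Delta_t$ lies in an $S$-arithmetic subgroup
$\Gamma_1$ of $D^\times/k^\times$.
\item[(T3)] Both $|t|_\infty$ and $|1/t|_\gp$ exceed a sufficiently large
constant that depends only on $k$ and $\gp$.
\end{itemize}

Let $v\in S$. By (T1) and the Skolem--Noether theorem, the subalgebra
$D\otimes k_v$ of $\Mat_2(K_v)$ is conjugate to $\Mat_2(k_v)$. This
con\-ju\-ga\-tion identifies $\bP^1(k_v)$ with a closed subset $\bP_v$ of
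$\bP^1(K_v)$, stable under $D^\times$ and of Hausdorff dimension at least
$1$. Let $e_v^+$ and $e_v^-$ be vectors spanning the two lines of $\bP_v$
fixed by $A_v$. We identify $G/A$ with the space of \emph{frames}
\[
 (\ell_\infty^+,\ell_\infty^-,\ell_\gp^+,\ell_\gp^-),
 \qquad \ell_v^\pm\in\bP_v,\quad \ell_v^+\ne\ell_v^-,
\]
by letting $gA$ correspond to the lines spanned by the vectors
$g_ve_v^\pm$.

Let $\phi$ be a pattern. We apply Lemma \ref{lem:lines} to the matrices of
the horizontal line through $0$, with $v=\infty$ and $s=t$. We also apply
it to those of the vertical line through $0$, with $v=\gp$ and $s=-1/t$.
By Lemma \ref{lem:descent} and property 4), the four lines obtained at the
origin form a frame $F(\phi)$. This defines a continuous map
$F\colon\Omega_0\to G/A$.

\begin{lemma}
\label{lem:equiv}
We have $F(\phi^z)=M_\phi(z)F(\phi)$ for each pattern $\phi$ and each
vertex $z$.
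\end{lemma}

\begin{proof}
By property 1), the line $\ell_\infty^+$ of $F(\phi^z)$ consists of the
vectors whose transport from $z$ to $z+(2n,0)$ tends to $0$ in
$K_\infty^2$ as $n\to+\infty$. The transport from $(2n,0)$ to $z+(2n,0)$
takes only finitely many values as $n$ varies. Hence, by Proposition
\ref{prop:flat}, this line is the image under $M_\phi(z)$ of the
corresponding line of $F(\phi)$. The other three lines are treated in the
same way.
\end{proof}

\begin{proposition}
\label{prop:compact}
Let $\Gamma$ be an $S$-arithmetic subgroup of $D^\times/k^\times$, and let
$\Omega$ be a closed translation invariant subset of $\Omega_0$. Then
\[
 Y(\Omega)=\{\Gamma\delta g\,;\ \delta\in\Delta_t,\ g\in G,\
   gA\in F(\Omega)\}
\]
is a compact $A$-invariant subset of $\Gamma\backslash G$.
\end{proposition}

\begin{proof}
Let $C$ be the preimage of $F(\Omega)$ in $G$. It is closed and has the
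form $C_1A$ with $C_1$ compact. Define
$y=(y_\infty,y_\gp)\colon G\to\bR^2$ by
\[
 y_v(g)=\log\big(\|g_ve_v^-\|/\|g_ve_v^+\|\big).
\]
We have $y(ga)=y(g)+\chi(a)$ for a proper homomorphism
$\chi\colon A\to\bR^2$. So the restriction of $y$ to $C$ is proper.

Let $g\in C$, with $gA=F(\phi)$ for some $\phi\in\Omega$. By Lemma
\ref{lem:equiv}, the element $M_\phi(z)g$ belongs to $C$ for each vertex
$z$. The matrices of horizontal edges and their inverses have norm $O(1)$
at $\gp$. The same is true at $\infty$ for those of vertical edges.
Together with property 1) of Lemma \ref{lem:lines}, this gives
\[
 y(M_\phi(z)g)-y(g)=
 \begin{cases}
  \pm(2\log|t|_\infty,\,0)+O(1)&\text{for $z=\pm(2,0)$,}\\
  \pm(0,\,2\log|1/t|_\gp)+O(1)&\text{for $z=\pm(0,2)$.}
 \end{cases}
\]
By (T3), one of these four moves decreases $|y_\infty|+|y_\gp|$ by at least
$1$, as long as this sum exceeds some constant depending on $t$. Iterating,
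we get $C\subseteq\Delta_tC_0$ for a compact set $C_0\subseteq C$. By (T2),
the group $\Delta_t$ meets only finitely many cosets $\Gamma\delta$. So
$Y(\Omega)$ is a finite union of images of $C_0$. Its invariance under $A$
is clear.
\end{proof}

Compact orbits can only come from periodic rows, in the following uniform
sense.

\begin{lemma}
\label{lem:periodic}
Let $g\in G$ be such that the $A$-orbit of $\Gamma_1g$ in
$\Gamma_1\backslash G$ is compact. Then there is an integer $q\ge1$ which
is a period of every row of every pattern $\phi$ for which $F(\phi)$ lies
in the $\Gamma_1$-orbit of the frame $gA$.
\end{lemma}

\begin{proof}
We have $\Gamma_1gA=\Gamma_1gA_1$ for some compact set $A_1\subset A$.
Choose a compact set $C_1\subset G$ with image $F(\Omega_0)$ in $G/A$. Any
element of $C_1\cap\Gamma_1gA$ has the form $\gamma ga$ with $a\in A_1$ and
with $\gamma$ in the finite set $\Gamma_1\cap C_1A_1^{-1}g^{-1}$. So the
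$\Gamma_1$-orbit of $gA$ meets $F(\Omega_0)$ in a finite number $m$ of
frames.

Let $\phi$ be as in the statement. By Lemma \ref{lem:equiv}, all frames
$F(\phi^z)$ are among these. Along any row, the lines $\ell_i^+$ thus take
at most $m$ values. By property 3) of Lemma \ref{lem:lines}, the line
$\ell_i^+$ determines $M_i$, hence also $\ell_{i+1}^+$. The doubly infinite
sequence $(\ell_i^+)$ is therefore periodic, with a period at most $m$.
Since it determines the labels of the row, we may take $q=m!$.
\end{proof}

\section{A family of patterns}
\label{sec:fam}

A first pattern $\phi_0$ is given by
\[
 \phi_0(2a+1,2b)=6(a+b),\qquad \phi_0(2a,2b+1)=3+6(a+b)
 \qquad(a,b\in\bZ).
\]
Its angles are $3$ and $-3$, arranged like a checkerboard. We derive other
patterns from it by dilating the plane by the factor $3$ and filling in
each dilated cell.

Let $\phi$ be a pattern and let $Q$ be a cell. Denote by $o$ its vertex,
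by $o+(\epsilon_1,0)$ its horizontal edge and by $o+(0,\epsilon_2)$ its
vertical edge, where $\epsilon_1,\epsilon_2\in\{\pm1\}$. Let $\alpha$ and
$\beta$ be the respective labels of these edges. On the \emph{block} $3Q$,
we write $(i,j)$ for the point $3o+(\epsilon_1i,\epsilon_2j)$, and we label
the eight edges in this block as follows:
\begin{equation}
\label{eq:subst}
\begin{array}{c|cccc}
 j=3&\beta+6&&\beta+4&\\
 j=2&&2\beta-\alpha&&\alpha-4\\
 j=1&\beta-4&&2\alpha-\beta&\\
 j=0&&\alpha+4&&\alpha+6\\ \hline
 &i=0&i=1&i=2&i=3
\end{array}
\end{equation}

\begin{proposition}
\label{prop:subst}
The rule \eqref{eq:subst} defines a pattern $\sigma\phi$. The map
$\sigma\colon\Omega_0\to\Omega_0$ is continuous and satisfies
$\sigma(\phi^z)=(\sigma\phi)^{3z}$ for each vertex $z$.
\end{proposition}

\begin{proof}
The coordinates on two adjacent blocks are mirror images of each other in
their common side. If this side is $j=0$ or $i=3$, the two blocks have the
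same $\alpha$, and the labels on that side involve only $\alpha$. The same
holds with $\beta$ for the sides $i=0$ and $j=3$. So $\sigma\phi$ is well
defined, and its labels have the required parities.

Put $\theta=\beta-\alpha$. The nine cells of the block, placed as in
\eqref{eq:subst}, have the angles
\begin{equation}
\label{eq:angles}
\begin{array}{|c|c|c|}\hline
 6-\theta&4-\theta&\theta-4\\ \hline
 -\theta-4&-3\theta&4-\theta\\ \hline
 \theta+4&-\theta-4&6-\theta\\ \hline
\end{array}
\end{equation}
Since $\theta$ is odd, the angle of the cell $[i,i+1]\times[j,j+1]$ is
congruent to $(-1)^{i+j}\theta$ modulo $4$. This proves (P2) inside a
block. Across the side of a block, it reduces (P2) for $\sigma\phi$ to
(P2) for $\phi$.

There are three cases in the verification of (P1). At $(3,0)$ and $(0,3)$,
the four angles are $6-\theta_1,\dots,6-\theta_4$, where
$\theta_1,\dots,\theta_4$ are the angles around the corresponding edge of
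$\phi$. As $\tau(6-\theta)=1/\tau(\theta)$, the condition is inherited from
$\phi$.

Each of the points $(1,0)$, $(0,1)$, $(3,2)$ and $(2,3)$ belongs to two
blocks. In each of these blocks, the two cells at this point have opposite
angles, by \eqref{eq:angles}. Thus (P1) holds because $\tau$ is an odd
function.

At $(2,1)$ and at $(1,2)$, the condition reads
\[
 \tau(-\theta-4)\,\tau(4-\theta)=\tau(6-\theta)\,\tau(-3\theta).
\]
This is the triplication formula
$\tan3x=-\tan x\,\tan(x+\pi/3)\tan(x-\pi/3)$ for $x=\pi\theta/12$. So
$\sigma\phi$ is a pattern. The remaining assertions are clear from the
definition.
\end{proof}

\begin{lemma}
\label{lem:aperiodic}
Let $q\ge1$. For all sufficiently large $j$ and every pattern $\phi$, the
row of $\sigma^j\phi$ through the origin does not have period $q$.
\end{lemma}

\begin{proof}
On this row, $\sigma$ replaces a label $\alpha$ with the three labels
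$\alpha+4$, $\alpha+6$, $\alpha+4$. If $\nu(i)$ denotes the number of digits
$1$ in the ternary expansion of $i$, we thus have
\[
 (\sigma^j\phi)(2i+1,0)=\phi(1,0)+4j+2\nu(i)\qquad(0\le i<3^j).
\]
So it is enough to show that $(\nu(i))_{i\ge0}$ is not periodic modulo $6$.
Suppose that it is, with least period $q_0$. As $\nu(3i)=\nu(i)$, the integer
$q_0$ is prime to $3$. Hence some period is congruent to $1$ modulo $3$.
However, $\nu(i+1)-\nu(i)$ equals $1$ for $i\equiv0$ and $-1$ for
$i\equiv1\bmod3$. This is a contradiction.
\end{proof}

\begin{proposition}
\label{prop:limit}
There is a non-empty closed translation invariant set
$\Omega_\infty\subset\Omega_0$ such that, for each $\phi\in\Omega_\infty$,
the rows of $\phi$ have no common period.
\end{proposition}

\begin{proof}
Let $\Omega_j$ be the union of all translates of $\sigma^j\Omega_0$. By
Proposition \ref{prop:subst}, this is a finite union of compact sets. The
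sets $\Omega_j$ are non-empty and decrease with $j$. By Lemma
\ref{lem:aperiodic}, their intersection has the stated properties.
\end{proof}

\section{Proof of the main results}
\label{sec:proof}

It remains to choose the parameter $t$.

\begin{proposition}
\label{prop:t}
Suppose either that $k=\bQ$, $\gp=p$ and $D=(-3,p^{2r}+1)_\bQ$, or that
$k=\bQ(\sqrt{-3})$ and $D=\Mat_2(k)$. Then there is $t\in k^\times$ with
$D_t\simeq D$ which satisfies {\rm(T1)}, {\rm(T2)} and {\rm(T3)}. In the
first case, $D$ is a division algebra.
\end{proposition}

\begin{proof}
We take for $t$ a large power of a generator of $\gp$, so that (T3) holds.
At each finite place $w$ of $K$ not dividing $2\gp$, the numbers $t$ and
$\det R$ and the elements of $\cU$ are units. Then the matrices
\eqref{eq:M} and their inverses are integral at $w$.

To get (T2), it therefore suffices to show, when $\gp\nmid2$, that
$\Delta_t$ is relatively compact in $\PGL_2(K_w)$ for the place $w$ of $K$
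above $2$. Indeed, $\Delta_t$ then normalizes a lattice of $\Mat_2(K_w)$.
So it normalizes an $\cO_S$-lattice of $\Mat_2(K)$, and also the
intersection of that lattice with $D_t$.

In the first case, put $t=p^{r3^j}$ with $j$ large. We have
\[
 u^6+1=(u^2+1)(u^4-u^2+1),
\]
and the last factor is a norm from $\bQ(\sqrt{-3})$ for each $u\in\bQ$.
Hence $D_t\simeq D$. As $t^2+1$ is a square in $\bR$ and in $\bQ_p$,
condition (T1) holds. If $p$ is odd, then $t^2+1\equiv2\bmod4$ is not a
norm from the unramified extension $\bQ_2(\sqrt{-3})$. So $D_t\otimes\bQ_2$
is a division algebra. Its multiplicative group is compact modulo the
center, and (T2) follows by Lemma \ref{lem:descent}. If $p=2$, then
$t^2+1\equiv2\bmod3$ is not a norm from $\bQ_3(\sqrt{-3})$, and $D$ is again
a division algebra.

In the second case, $D_t$ is split for every $t$ because $-3$ is a square
in $k$. Suppose that $\gp\nmid2$. The algebra $(-3,2)_\bQ$ is ramified at
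$2$. So, for the value $t=1$, the matrices \eqref{eq:M} lie in a compact
subgroup of $\PGL_2(K_w)$, and they normalize a lattice of $\Mat_2(K_w)$.
The normalizer of this lattice in $\PGL_2(K_w)$ is compact and open. It
therefore contains $\Delta_t$ whenever $t$ is close enough to $1$ in $K_w$.
Arbitrarily large powers of a generator of $\gp$ have this property.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:split}]
Choose $t$ as in Proposition \ref{prop:t}, identify $D$ with $D_t$, and let
$\Gamma$ be the given lattice. By Propositions \ref{prop:compact} and
\ref{prop:limit}, the set $Y=Y(\Omega_\infty)$ is non-empty, compact and
$A$-invariant.

We first show that $Y$ contains no compact $A$-orbit. A point of $Y$ has
the form $\Gamma\delta g$, with $\delta\in\Delta_t$ and $gA=F(\phi)$ for
some $\phi\in\Omega_\infty$. If its orbit is compact, then so is that of
$\Gamma_1\delta g=\Gamma_1g$, since $\Gamma$ and $\Gamma_1$ are
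commensurable. By Lemma \ref{lem:periodic}, the rows of $\phi$ then have a
common period. This contradicts Proposition \ref{prop:limit}.

Next, for $v\in S$, let $\cE_v\subset\bP_v$ be the set of lines spanned by
the vectors $h_ve_v^\pm$ with $h\in G$ and $\Gamma h\in Y(\Omega_0)$. It is
contained in countably many projective images of the set in property 2) of
Lemma \ref{lem:lines}. Therefore
\begin{equation}
\label{eq:dim}
 \dim_H\cE_v<1\qquad(v\in S).
\end{equation}

Suppose now that $Y$ contains a closed orbit $xH$, where $x=\Gamma h$ and
$H$ is a closed subgroup containing $A$. Let $f\in H$, let $v\in S$, and let
$\ell$ be the line spanned by $f_ve_v^+$ or by $f_ve_v^-$. Since $xaf\in Y$
for all $a\in A$, we have $h_vA_v\ell\subseteq\cE_v$. If $\ell$ were not
fixed by $A_v$, the set $A_v\ell$ would be the complement of two points in
$\bP_v$, contrary to \eqref{eq:dim}. So $f_v$ permutes the two lines fixed
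by $A_v$. It follows that $A$ is an open subgroup of $H$, of index at most
$4$. Then $xA$ is open and closed in the compact orbit $xH$, and we have
just excluded compact $A$-orbits. Thus $Y$ contains no homogeneous closed
set.

In particular, the $A$-orbits in $Y$ are bounded and not closed. Finally,
as $A$ is abelian and $Y$ is compact and metrizable, there is an
$A$-invariant ergodic probability measure on $Y$. Its support is not
homogeneous, so neither is the measure.
\end{proof}

\medskip
The periodic patterns $\sigma^j\phi_0$ give some further information, to be
compared with the density results and conjectures of \cite{ELMV}. Each of
the above spaces $X$ has a compact nowhere dense subset that contains
infinitely many compact $A$-orbits, namely $Y(\Omega_0)$. Indeed, this set
is compact, and it has empty interior by \eqref{eq:dim}. Write
$F(\sigma^j\phi_0)=g_jA$. Apply Proposition \ref{prop:compact} to $\Gamma_1$
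and to the finite set of translates of $\sigma^j\phi_0$. In view of Lemma
\ref{lem:equiv}, it shows that the orbit of $\Gamma_1g_j$ is compact. By
Lemmas \ref{lem:periodic} and \ref{lem:aperiodic}, each such orbit occurs
for only finitely many $j$. As $\Gamma$ and $\Gamma_1$ are commensurable,
the orbits of the points $\Gamma g_j\in Y(\Omega_0)$ are also compact, and
infinitely many of them are distinct.

\end{document}
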